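\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\st}[1]{\par\medskip{\bf #1}\ }
\newcommand{\qed}{\hfill$\Box$\par\medskip}

\begin{document}
\title{The coarse Novikov conjecture fails for a space which admits a coarse
embedding into a uniformly convex Banach space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a coarse disjoint union of finite graphs of bounded degree which
embeds coarsely into a uniformly convex Banach space, although its coarse
assembly map is not rationally injective. This is a counterexample to a theorem
published by Kasparov and Yu in 2006. The class in the kernel has a maximal
index of infinite order. The embedding comes from a general result: under a
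growth condition, a fibred coarse embedding into Hilbert space can be converted
into a genuine coarse embedding into a uniformly convex space.
\end{abstract}

\tableofcontents

\section{Introduction}

Our purpose is to prove the following result.

\st{Theorem 1.1.} {\it There is a coarse disjoint union $X$ of finite connected
graphs of uniformly bounded degree with the following properties.
\begin{itemize}
\item[(a)] $X$ admits a coarse embedding into a uniformly convex Banach space.
Moreover, for every $\kappa>1$ it admits a coarse embedding into a Banach space
in which
\begin{equation}\label{par}
\|a+b\|^2+\|a-b\|^2\leq 2\kappa\big(\|a\|^2+\|b\|^2\big)
\quad\mbox{for all } a,b .
\end{equation}
\item[(b)] There is a class $z\in\lim_{d\to\infty}K_1(P_d(X))$ such that
$\mu(z)=0$ in $K_1(C^*(X))$, while $\mu_{\max}(z)$ has infinite order in
$K_1(C^*_{\max}(X))$. In particular, $\mu$ is not rationally injective.
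\end{itemize}}

Here $P_d(X)$ is the Rips complex, and $\mu$ and $\mu_{\max}$ are the assembly
maps into the $K$-theory of the Roe algebra and of the maximal Roe algebra. The
coarse Novikov conjecture is the assertion that $\mu$ is injective for spaces
of bounded geometry. It is a criterion for the non-vanishing of higher indices
of elliptic operators. G.~Yu proved that $\mu$ is an isomorphism if the space
embeds coarsely into Hilbert space \cite{Yu}. This is the case $\kappa=1$ of
(\ref{par}), so the range of $\kappa$ in Theorem 1.1 is the largest possible.

Expander graphs do not embed coarsely into Hilbert space, and they can make
$\mu$ non-surjective \cite{HLS}. Two ways of weakening Yu's hypothesis have
been much studied. The first is to enlarge the target. The main theorem of
G.~Kasparov and G.~Yu in \cite{KY} asserts that $\mu$ is injective for every
discrete metric space with bounded geometry which embeds coarsely into a
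uniformly convex Banach space. The question of whether every such metric space
embeds in this way led to the super-expanders of V.~Lafforgue \cite{Laf} and of
M.~Mendel and A.~Naor \cite{MN}. The second way is to ask for an embedding only
locally. X.~Chen, Q.~Wang and G.~Yu introduced fibred coarse embeddings into
Hilbert space and showed that they force $\mu_{\max}$ to be an isomorphism
\cite{CWY}. M.~Finn-Sell showed that they also force $\mu$ to be injective
\cite{FS}; see \cite{GLW} for finite products of such spaces.

Two recent preprints of OpenAI show that neither $\mu$ nor $\mu_{\max}$ is
rationally injective for arbitrary spaces of bounded geometry \cite{O1,O2}.
Thus non-injectivity by itself is not new. We do not use those constructions,
and we make no claim that the mechanism in section 4 differs from theirs. The
content of Theorem 1.1 is that the conjecture fails inside a class for which it
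has been regarded as proved for twenty years.

{\em Theorem 1.1 contradicts the main theorem of \cite{KY}.} We have therefore
kept the proof elementary. Apart from classical facts, it uses only the
expansion of $SL_2(\Z/p^i\Z)$ and the maximal coarse Baum--Connes conjecture
for a disjoint union of cycles. We comment on the conflict in Remark 5.6. The
theorem on Banach spaces with Property (H) in \cite{CWY2} is not affected: it
rests on a different hypothesis, which excludes expanders \cite{BGL}.

Part (a) is obtained from a link between the two approaches above.

\st{Theorem 1.2.} {\it Let $Y$ be a discrete metric space with bounded geometry
which admits a fibred coarse embedding into Hilbert space, with lower control
function $\rho_1\geq0$. Suppose that there are $A,\alpha>0$ such that
\begin{equation}\label{growth}
\log \#B(y,r)\leq A\big(1+\rho_1(r)\big)^{\alpha}
\quad\mbox{for all } y\in Y,\ r\geq 0 .
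\end{equation}
Then $Y$ admits a coarse embedding into a uniformly convex Banach space.}

\medskip
This applies to expanders of large girth, a case asked about in \cite{MN}, and
that is how we shall use it. The space $X$ is made from large squares in
$\Z^2$. Each vertex is replaced by an expander whose size grows with the
distance to the boundary, and neighbouring expanders are joined with a twist.
The twist prevents the Rips complex from filling the boundary of a square. The
Roe algebra, on the other hand, contains the projection onto the functions
which are constant on each expander, as in \cite{HLS}. On the range of this
projection the twist disappears, and the boundary is filled.

In section 2 we recall fibred coarse embeddings and extract from them a kernel
which is Euclidean on small sets. Section 3 fixes notation for the assembly
maps. In section 4 we construct $X$ and prove Theorem 1.1(b). In section 5 we
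reduce Theorem 1.1(a) and Theorem 1.2 to a statement at a single scale. That
statement is proved in section 7, by means of the kernels on $L^q$ constructed
in section 6.

We write $\#S$ for the cardinality of a set, $B(y,r)$ for a closed ball, and
$\cK$ for the compact operators on a fixed separable infinite dimensional
Hilbert space $H_0$. Bounded geometry means that $\sup_y\#B(y,r)<\infty$ for
each $r$. In a coarse disjoint union of finite connected graphs $G_i$, each
$G_i$ has its path metric, and points of $G_i$ and $G_j$ with $i<j$ are placed
at distance $\sum_{l\leq j}\#G_l$.

\section{Fibred coarse embeddings and locally Euclidean kernels}

A {\em control function} is a non-decreasing function on $[0,\infty)$ which
tends to infinity. A map $f$ into a Banach space is a {\em coarse embedding} if
$$\rho_1(d(x,y))\leq\|f(x)-f(y)\|\leq\rho_2(d(x,y))$$
for two control functions $\rho_1,\rho_2$. We always arrange that
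$0\leq\rho_1\leq\rho_2$ and $\rho_1(0)=0$.

\st{Definition 2.1.} (\cite{CWY}) A {\em fibred coarse embedding} of $Y$ into a
Hilbert space $H$ consists of Hilbert spaces $H_y$, points $s(y)\in H_y$
($y\in Y$), and control functions $\rho_1,\rho_2$, subject to the following
requirement. For each $r>0$ there is a bounded set $K\subset Y$ such that every
$C\subset Y\setminus K$ of diameter less than $r$ carries affine isometries
$t_C(y):H_y\to H$ ($y\in C$) for which
\begin{itemize}
\item[(1)] the map $y\mapsto t_C(y)(s(y))$ on $C$ has controls $\rho_1,\rho_2$;
\item[(2)] $t_C(y)\circ t_{C'}(y)^{-1}$ is independent of $y\in C\cap C'$.
\end{itemize}

For fixed $r$, condition (2) shows that
$$\psi(x,y)=\|t_C(x)(s(x))-t_C(y)(s(y))\|^2$$
does not depend on $C\ni x,y$. It is defined for $x,y\notin K$ with $d(x,y)<r$.
This kernel is all that we shall use.

\st{Example 2.2.} Let $Y$ be a coarse disjoint union of finite connected graphs
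of bounded degree whose girths tend to infinity. The universal covers are
trees, which embed equivariantly into Hilbert space with distances $\sqrt d$.
So $Y$ has a fibred coarse embedding with $\rho_1(r)=\rho_2(r)=\sqrt r$ and
$\psi=d$ \cite[Theorem 2.2 and Example 2.5]{CWY}. Balls grow at most
exponentially, so (\ref{growth}) holds with $\alpha=2$. \qed

The next lemma passes from sets of small diameter to sets of small cardinality.
Metrics which are Euclidean on all small subsets were studied in \cite{ALN}.

\st{Lemma 2.3.} {\it Let $Y$ have bounded geometry and a fibred coarse
embedding into Hilbert space. For every integer $n\geq1$ and every $L>0$ there
are a finite set $K\subset Y$ and a kernel $\Psi$ on $Y\setminus K$ such that
\begin{itemize}
\item[(1)] every $C\subset Y\setminus K$ with $\#C\leq n$ has a map
$f_C:C\to\R^n$ satisfying $\Psi(x,y)=|f_C(x)-f_C(y)|^2$;
\item[(2)] $\frac12\min\{\rho_1(d(x,y))^2,L\}\leq\Psi(x,y)
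\leq 1+\rho_2(d(x,y))^2$.
\end{itemize}}

{\bf Proof.} Choose $D$ with $\rho_1(D)^2\geq L$ and
$e^{-\rho_1(D)^2/L}\leq 1/(nL)$. Take $K$ and $\psi$ for $r=nD+1$. Put
$k(x,y)=e^{-\psi(x,y)/L}$ if $d(x,y)\leq D$, and $k(x,y)=0$ otherwise. Define
$\Psi(x,x)=0$ and
$$\Psi(x,y)=1+L\big(1-k(x,y)\big)\qquad(x\neq y).$$
Then (2) follows from $\frac12\min\{t,1\}\leq1-e^{-t}\leq t$ when
$d(x,y)\leq D$, and from $L\leq\rho_1(D)^2$ when $d(x,y)>D$.

Let $\#C\leq n$. Split $C$ into the classes of the equivalence relation
generated by $d(x,y)\leq D$. Each class has diameter less than $r$. Let $k'$ be
the matrix equal to $e^{-\psi/L}$ within each class and to $0$ between classes.
It is positive semidefinite, because Gaussian kernels on Hilbert space are. The
entries of $k|_{C\times C}-k'$ are at most $1/(nL)$ in absolute value, so this
difference has norm at most $1/L$. Hence $\frac12(I+Lk|_{C\times C})$ is the
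Gram matrix of vectors $f_C(x)\in\R^n$. These vectors satisfy (1). \qed

\section{The reduced and maximal assembly maps}

Let $X$ be a discrete metric space with bounded geometry. Write $\C[X]$ for the
$*$-algebra of $X\times X$ matrices $T$ with uniformly bounded entries in $\cK$
such that $T(x,y)=0$ when $d(x,y)$ exceeds some constant. Its norm closure on
$\ell^2(X)\otimes H_0$ is the Roe algebra $C^*(X)$. Its enveloping
$C^*$-algebra is the maximal Roe algebra $C^*_{\max}(X)$ \cite{GWY}. The map
$\mu$ is the composition
$$\lim_{d\to\infty}K_*(P_d(X))\stackrel{\mu_{\max}}{\longrightarrow}
K_*(C^*_{\max}(X))\longrightarrow K_*(C^*(X)),$$
and both arrows are natural for inclusions of subspaces (see
\cite{GWY,CWY,WY}). By \cite[Theorem 1.1]{CWY}, $\mu_{\max}$ is an isomorphism
for every space with bounded geometry which admits a fibred coarse embedding
into Hilbert space, and in particular for one which admits a coarse embedding.

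\st{Lemma 3.1.} {\it Let $C\subset X$ be a subspace which embeds coarsely into
Hilbert space, and let $U\in 1+\C[C]$ be a unitary. Suppose that $[U]$ has
infinite order in $K_1(C^*_{\max}(X))$ and vanishes in $K_1(C^*(X))$. Then $X$
satisfies Theorem 1.1(b).}

\medskip
{\bf Proof.} There is a class $z_0\in\lim_d K_1(P_d(C))$ with
$\mu_{\max}(z_0)=[U]$ in $K_1(C^*_{\max}(C))$. By naturality, its image $z$ in
$\lim_d K_1(P_d(X))$ has the required properties. \qed

\section{The space $X$ and a class with vanishing index}

\subsection*{\it \S 4.1. The construction}

Fix a free subgroup $\Gamma\subset SL_2(\Z)$ with free basis
$a_1,a_2,c_1,c_2$. We use the following theorem of Bourgain and Varj\'u
\cite[Theorem 1]{BV}. If a finite symmetric set generates a Zariski dense
subgroup of $SL_2(\Z)$, then the Cayley graphs of the reductions of this
subgroup modulo all positive integers form an expander family; and the
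reduction is onto for all moduli prime to some fixed integer. The group
$\langle a_1,a_2\rangle$ is Zariski dense, as it is not virtually solvable. So
we can fix a prime $p$ such that the Cayley graphs of
$$V_i=SL_2(\Z/p^i\Z)\qquad(i\geq0)$$
with respect to $a_1,a_2$ are connected and have a uniform spectral gap. The
group $V_0$ is trivial, and $\#V_{i+1}\leq p^3\,\#V_i$.

For $m\geq1$ let $Q_m=\{-m,\dots,m\}^2$, with its usual grid edges. Let
$e_1,e_2$ be the standard basis of $\Z^2$. The {\em height} of $u\in Q_m$ is
$h(u)=m-\|u\|_\infty$.

\st{Definition 4.1.} The graph $X_m$ has vertices $(u,g)$, where $u\in Q_m$ and
$g\in V_{h(u)}$. For $j=1,2$ it has
\begin{itemize}
\item an edge labelled $a_j$ from $(u,g)$ to $(u,a_jg)$;
\item an edge labelled $c_j$ from $(u,g)$ to $(u+e_j,g')$ whenever
$$g'\equiv c_jg \pmod{p^{\,\min\{h(u),\,h(u+e_j)\}}}.$$
\end{itemize}
Edges may be traversed backwards, with the inverse label. We let $X$ be the
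coarse disjoint union of the $X_m$. \qed

Each $X_m$ is connected and has degree at most $4+4p^3$. The {\em fibre} over
$u$ is $\{u\}\times V_{h(u)}$. Every path in $Q_m$ lifts to $X_m$ from any point
of its initial fibre. The label $\gamma\in\Gamma$ of a path in $X_m$ is the
product of its edge labels, with later edges on the left. If the path goes from
$(u,g)$ to $(u',g')$ and stays at height at least $i$, then
\begin{equation}\label{label}
g'\equiv\gamma g\pmod{p^i}.
\end{equation}

The fibres over the boundary of $Q_m$ are single points and form a cycle
$C_m\subset X_m$. The distance in $X_m$ between two points of $C_m$ lies between
their grid distance and twice that distance. Hence $C=\bigsqcup C_m\subset X$
embeds coarsely into $\R^3$, by sending $u\in C_m$ to $(u,m^2)$.

Let $S$ be the permutation operator on $\ell^2(X)$ which moves each $C_m$ one
step counterclockwise and fixes all other points. Choose a unit vector
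$v_0\in H_0$, let $e\in\cK$ be the projection onto $\C v_0$, and put
$$U=1+(S-1)\otimes e\ \in\ 1+\C[C].$$

\subsection*{\it \S 4.2. The maximal index}

Define a function $w$ on the oriented edges of $Q_m$ as follows. It equals $1$
on the edges from $(k,0)$ to $(k,1)$ with $k\geq1$, equals $-1$ on their
reverses, and vanishes elsewhere. Pull $w$ back to $X_m$, with value $0$ on the
edges inside fibres. Its sum along a closed path is the winding number of the
projected path around $(\frac12,\frac12)$. In particular its sum along $C_m$ is
$1$.

\st{Lemma 4.2.} {\it For each $L$, and all sufficiently large $m$, the sum of
$w$ along every closed path of length at most $L$ in $X_m$ is zero.}

\medskip
{\bf Proof.} Suppose that the sum is not zero. Then each coordinate of the
projected path takes both a value $\leq0$ and a value $\geq1$. So the path
stays over $\|u\|_\infty\leq L$. By (\ref{label}) its label satisfies
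$\gamma\equiv1\pmod{p^{m-L}}$. Only finitely many $\gamma$ have length at most
$L$, so $\gamma=1$ once $m$ is large. Deleting the letters $a_j^{\pm1}$ then
leaves a word which is trivial in the free group on $c_1,c_2$. This word spells
the projected path. That path therefore reduces to a point by removal of
backtracks, and its winding number is zero, a contradiction. \qed

Thus, for fixed $d$ and large $m$, the function $w$ extends to a cocycle on
$P_d(X_m)$ which detects $C_m$. The lifting argument of \cite{GWY} carries this
over to the maximal Roe algebra.

\st{Proposition 4.3.} {\it The class $[U]$ has infinite order in
$K_1(C^*_{\max}(X))$.}

\medskip
{\bf Proof.} For $x,y\in X_m$ let $w(x,y)$ be the sum of $w$ along a chosen
geodesic from $y$ to $x$. By Lemma 4.2, for each $R$ and all large $m$,
$$w(x,y)=-w(y,x),\qquad w(x,y)+w(y,y')=w(x,y')$$
whenever $d(x,y),d(y,y')\leq R$. Let
$A_m=C(\mathbb T,\cK(\ell^2(X_m)\otimes H_0))$. For $T\in\C[X]$ define
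$T_m\in A_m$ by
$$T_m(\zeta)=\big(\zeta^{w(x,y)}T(x,y)\big)_{x,y\in X_m}.$$
The sequence $(T_m)$ is bounded, by bounded geometry. The identities above show
that $T\mapsto[(T_m)]$ is a $*$-homomorphism from $\C[X]$ to
$\prod A_m/\bigoplus A_m$. It extends to $C^*_{\max}(X)$.

The image of $U$ is represented by unitaries $U_m\in1+A_m$. Each $U_m(\zeta)$
is a weighted cyclic permutation, extended by the identity, and has determinant
$\pm\zeta$. So $[U_m]$ generates $K_1(A_m)\cong\Z$. If $k[U]=0$, exactness shows
that $k[(U_m)]\in K_1(\prod A_m)$ comes from $\bigoplus K_1(A_m)$. Then
$k[U_m]=0$ for large $m$, and $k=0$. \qed

\subsection*{\it \S 4.3. The reduced index}

Let $Q=\bigsqcup Q_m$. Let $W:\ell^2(Q)\otimes H_0\to\ell^2(X)\otimes H_0$ be
the isometry which replaces $\delta_u$ by the normalized characteristic
function of the fibre over $u$.

\st{Lemma 4.4.} {\it Let $T$ be a $Q\times Q$ matrix with uniformly bounded
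entries in $\cK$, such that $T(u,u')=0$ unless $u,u'$ are equal or adjacent.
Then $WTW^*\in C^*(X)$.}

\medskip
{\bf Proof.} Let $a_j$ act on each fibre by left multiplication, and put
$$\mathsf M=\tfrac12+\tfrac18\big(a_1+a_1^{-1}+a_2+a_2^{-1}\big).$$
This is a positive contraction of propagation one. By the uniform spectral gap,
$\mathsf M^n$ converges in norm to the projection $P=WW^*$.

Define $\widetilde T\in\C[X]$ as follows. Put $\widetilde T(x,x)=T(u,u)$ for $x$
over $u$. If $u,u'$ are adjacent and their fibres have $n$ and $n'$ points, then
exactly $\max\{n,n'\}$ edges join these fibres. For each such edge $xx'$ put
$$\widetilde T(x,x')=\frac{\sqrt{nn'}}{\max\{n,n'\}}\,T(u,u').$$
Let all other entries be zero. Then $W^*\widetilde TW=T$, and so
$$WTW^*=P\widetilde TP=\lim_{n\to\infty}\mathsf M^n\widetilde T\mathsf M^n
\in C^*(X).$$ \qed

\st{Proposition 4.5.} {\it The unitary $U$ is a product of three unitaries of
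finite order in $1+C^*(X)$. Hence $[U]=0$ in $K_1(C^*(X))$.}

\medskip
{\bf Proof.} We use the classical description of a planar graph by
permutations. Let $\cE$ be the set of oriented edges of $Q$. Let $\sigma$
reverse each edge. Let $\tau$ send an edge to the next one, counterclockwise,
with the same source. Then $\sigma^2=1$, and $\tau^{12}=1$ because the degrees
are $2$, $3$ or $4$. The cycles of $\tau\sigma$ are the boundaries of the faces:
the unit squares, traversed clockwise, and the boundary of each $Q_m$,
traversed counterclockwise. Thus $\tau\sigma=\omega\beta$, where $\omega$
consists of the first kind of cycles and $\beta$ of the second. Note that
$\omega^4=1$.

Embed $\ell^2(\cE)$ isometrically in $\ell^2(Q)\otimes H_0$ by sending the edges
with source $u$ to orthonormal vectors in $\delta_u\otimes H_0$. If $u$ is on
the boundary, send its counterclockwise boundary edge to $\delta_u\otimes v_0$.
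Let $J$ be this embedding followed by $W$. The formula
$$\widehat\pi=1+J(\pi-1)J^*$$
defines a homomorphism from the permutations of $\cE$ to the unitaries on
$\ell^2(X)\otimes H_0$. Each of $\sigma,\tau,\omega$ moves sources by at most one
step, so $\widehat\sigma,\widehat\tau,\widehat\omega\in1+C^*(X)$ by Lemma 4.4.
The boundary fibres are points, so
$$U=\widehat\beta=\widehat\omega^{-1}\,\widehat\tau\,\widehat\sigma .$$
A unitary of finite order has finite spectrum and is therefore an exponential.
\qed

Lemma 3.1 and Propositions 4.3 and 4.5 prove Theorem 1.1(b).

\section{Reduction of the embedding problem to a single scale}

Call a Banach space {\em $\kappa$-Hilbertian} if it satisfies (\ref{par}). This
class is closed under $\ell^2$-sums. If $\kappa<2$, then any two unit vectors
satisfy $\min\|a\pm b\|\leq\sqrt{2\kappa}<2$, so the space is uniformly
non-square. The same holds for every space finitely representable in it.
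Uniformly non-square spaces are reflexive \cite{Ja}, so the space is
superreflexive, and hence has an equivalent uniformly convex norm \cite{En}.

\st{Definition 5.1.} A metric space $Y$ has {\em property $(E_\kappa)$} if for
all $\varepsilon,S>0$ there are a $\kappa$-Hilbertian space $E$, a bounded map
$f:Y\to E$ and a number $D$ such that
$$\|f(x)-f(y)\|\leq\varepsilon\ \mbox{ if } d(x,y)\leq S,\qquad
\|f(x)-f(y)\|\geq1\ \mbox{ if } d(x,y)\geq D.$$

\st{Lemma 5.2.} {\it A space with property $(E_\kappa)$ embeds coarsely into a
$\kappa$-Hilbertian space.}

\medskip
{\bf Proof.} Take $f_n$ and $D_n$ for $\varepsilon=2^{-n}$ and $S=n$. Fix $y_0$,
and put $f(y)=(f_n(y)-f_n(y_0))_{n\geq1}$ in the $\ell^2$-sum of the targets.
For $d=d(x,y)$ we have
$$\#\{n: \max(n,D_n)\leq d\}\ \leq\ \|f(x)-f(y)\|^2\ \leq\
1+4\sum_{n<d}\sup\|f_n\|^2 .$$ \qed

Sections 6 and 7 contain the proof of the following statement.

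\st{Theorem 5.3.} {\it A space $Y$ as in Theorem 1.2 has property $(E_\kappa)$
for some $\kappa<2$. If $\alpha\leq2$, it has property $(E_\kappa)$ for every
$\kappa>1$.}

\medskip
Theorem 1.2 follows from this and Lemma 5.2. We cannot apply Theorem 5.3
directly to $X$, which has no fibred coarse embedding into Hilbert space, by
\cite{FS} and section 4. Instead we compare pieces of $X$ with graphs of large
girth.

Map $\Gamma$ onto $(\Z/p^i\Z)^2\times V_i$ by $a_j\mapsto(0,a_j)$ and
$c_j\mapsto(e_j,c_j)$. Let $G_i$ be the resulting Cayley graph, with edges given
by left multiplication, and let $G=\bigsqcup_{i\geq0}G_i$. Since $\Gamma$ is
free and $\Gamma\subset SL_2(\Z)$, the girth of $G_i$ tends to infinity.

For $v\in\Z^2$ and an integer $R\geq1$, let $X_{m,v}$ be the part of $X_m$ over
$\{u\in Q_m:\|u-v\|_\infty\leq R\}$. If it is non-empty, let $i$ be the least
height of its points. Reduction of both coordinates modulo $p^i$ gives a map
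$$\pi_{m,v}:X_{m,v}\to G_i ,$$
which sends adjacent vertices to adjacent or equal vertices.

\st{Lemma 5.4.} {\it Let $D\geq0$ be an integer. If $x,x'\in X_{m,v}$ and
$d(\pi_{m,v}(x),\pi_{m,v}(x'))\leq D$, then $d(x,x')\leq3D+12R$.}

\medskip
{\bf Proof.} First observe that, for $0\leq l\leq h(u)$,
\begin{equation}\label{fibre}
g\equiv g'\!\!\pmod{p^l}\quad\Longrightarrow\quad
d\big((u,g),(u,g')\big)\leq2(h(u)-l).
\end{equation}
Indeed, walk from $u$ straight towards a nearest side of $Q_m$ until the height
is $l$. By (\ref{label}), the lifts of this walk from the two points end at the
same vertex.

Write $x=(u,g)$ and $x'=(u',g')$. Note that $h(u')\leq i+2R$. Suppose that
$i\leq D+2R$. Lift a path of length at most $4R$ from $u$ to $u'$, and then use
(\ref{fibre}) with $l=0$. This gives $d(x,x')\leq4R+2(D+4R)$.

Suppose that $i>D+2R$. Take a word of length at most $D$ leading from
$\pi_{m,v}(x)$ to $\pi_{m,v}(x')$. We can follow the same word in $X_m$ starting
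at $x$, and the path stays at height at least $i-D$. Let $(u'',g'')$ be its
endpoint. Then $u''\equiv u'\pmod{p^i}$ and $\|u''-u'\|_\infty\leq D+2R<p^i$, so
$u''=u'$. Also $g''\equiv g'\pmod{p^{i-D}}$ by (\ref{label}). Now (\ref{fibre})
gives $d(x,x')\leq D+2(D+2R)$. \qed

We glue the pieces by a partition of unity, in the manner of \cite{DG}.

\st{Proposition 5.5.} {\it If $G$ has property $(E_\kappa)$, then so does $X$.}

\medskip
{\bf Proof.} Fix $\varepsilon,S>0$. Apply Definition 5.1 to $G$ with parameters
$\varepsilon$ and $1$, obtaining $f:G\to E$ and an integer $D$. Choose
$B\geq\max\{1,\sup\|f\|\}$ and an integer $R\geq B/\varepsilon$. For
$v\in R\Z^2$ put
$$\phi_v(u)=\max\{0,\,1-\|u-v\|_\infty/R\}.$$
At each $u$, at most four of these functions are non-zero, and one of them is
at least $\frac12$. Define a bounded map $F$ from $X$ to the $\ell^2$-sum of
copies of $\C\oplus_2E$, indexed by the pairs $(m,v)$. Its coordinates are
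$$F_{m,v}(x)=\phi_v(u)\,\big(B\oplus f(\pi_{m,v}(x))\big)
\qquad\mbox{for } x=(u,g)\in X_{m,v},$$
and $F_{m,v}(x)=0$ for $x\notin X_{m,v}$.

Let $x,x'\in X_m$ be adjacent. At most eight coordinates are non-zero at $x$ or
$x'$. For each of them both points lie in $X_{m,v}$, and the coordinate changes
by at most $\sqrt2B/R+\varepsilon\leq3\varepsilon$. So $F$ is
$9\varepsilon$-Lipschitz on each $X_m$. Redefine $F$ to be zero on the finitely
many $X_m$ which lie within distance $S$ of another component. Then
$\|F(x)-F(x')\|\leq9\varepsilon S$ whenever $d(x,x')\leq S$.

Now suppose that $d(x,x')$ exceeds both $3D+12R$ and the diameter of the union
of the exceptional components. We may assume that $x=(u,g)$ lies in a component
$X_m$ which is not exceptional. Choose $v$ with $\phi_v(u)\geq\frac12$. If
$x'\notin X_{m,v}$, then $\|F(x)-F(x')\|\geq\frac12$. If
$x'=(u',g')\in X_{m,v}$, then Lemma 5.4 gives
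$\|f(\pi_{m,v}(x))-f(\pi_{m,v}(x'))\|\geq1$. With $t=B|\phi_v(u)-\phi_v(u')|$,
the two summands of the coordinate $(m,v)$ show that
$$\|F(x)-F(x')\|\geq\max\{t,\ \tfrac12-t\}\geq\tfrac14 .$$
As $\varepsilon$ was arbitrary, the maps $4F$ establish $(E_\kappa)$. \qed

{\bf Proof of Theorem 1.1.} Part (b) was proved in section 4. By Example 2.2 and
Theorem 5.3, the space $G$ has property $(E_\kappa)$ for every $\kappa>1$. By
Proposition 5.5 and Lemma 5.2, $X$ embeds coarsely into a $\kappa$-Hilbertian
space. For $\kappa<2$ that space has an equivalent uniformly convex norm. \qed

{\bf Remark 5.6.} Let $F:X\to E$ be such an embedding. The operators
$\mathsf M^n-P$ from Lemma 4.4 tend to zero in norm on $\ell^2(V_i)$, uniformly
in $i$. They do not do so on $\ell^2(V_i;E)$. For suppose that their norms there
were at most $\frac12$ for one $n$ and all $i$. Then on each fibre, with
normalized counting measure,
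$$\|F-PF\|\leq2\|F-\mathsf M^nF\|\leq2n\rho_2(1).$$
This is impossible, since $\#V_i\to\infty$ and $X$ has bounded geometry. So
tensoring with the identity of $E$ is discontinuous, for the operator norm, on
the very operators which make $[U]$ vanish. The method of \cite{KY} twists
operators of finite propagation by almost flat bundles of Banach spaces. An
argument of that kind has to confront this discontinuity when it passes to
$C^*(X)$. We have not traced the conflict to a particular line of \cite{KY}.

Our example does not decide whether a coarse embedding into a uniformly convex
space forces $\mu_{\max}$ to be injective. Nor does it decide whether it forces
$\mu$ to be injective when the space is a finitely generated group.

\section{Rapidly decaying kernels on $L^q$}

The Gaussian $e^{-t}$, evaluated at $t=\Psi/R$ with $R$ large, decays too slowly
to be square summable on a space of exponential growth. On $L^q$ with $q>2$ one
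can also use complex exponents, and a suitable average of these decays faster.
The idea of improving decay by integrating over a complex parameter comes from
harmonic analysis on free groups; compare \cite{PS}.

Fix $2<q<\infty$, with conjugate exponent $q'$, and put
$$\theta=\arctan\sqrt{q-1}-\arctan\frac1{\sqrt{q-1}} .$$
Then $0<\theta<\pi/2$, and $\theta\to\pi/2$ as $q\to\infty$. Let
$\Omega=\{z\neq0:\arg z=\pm\theta\}$.

\st{Lemma 6.1.} {\it For $z\in\Omega$ and $n\geq1$ there are radial functions
$\xi^z\in L^q(\R^n)$ and $\eta^z\in L^{q'}(\R^n)$ of norm one, depending
continuously on $z$, whose translates by $v,v'\in\R^n$ satisfy
$$\int_{\R^n}\xi^z_v\,\eta^z_{v'}=e^{-z|v-v'|^2},\qquad
\|\xi^z_v-\xi^z_{v'}\|_q\leq\omega\big(|z|\,|v-v'|^2\big).$$
Here $\omega:[0,\infty)\to[0,2]$ is non-decreasing, depends only on $q$, and
tends to $0$ at $0$.}

\medskip
{\bf Proof.} By complex conjugation we may assume that $\arg z=\theta$. For
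$c>0$ put
$$s=c\Big(\frac1q+\frac{i}{\sqrt{qq'}}\Big),\qquad
s'=c\Big(\frac1{q'}-\frac{i}{\sqrt{qq'}}\Big).$$
Then $s+s'=c$ and $\arg(ss')=\theta$. So there is a unique $c$, proportional to
$|z|$, with $ss'/c=z$. Define
$$\xi^z(t)=(c/\pi)^{n/(2q)}e^{-s|t|^2},\qquad
\eta^z(t)=(c/\pi)^{n/(2q')}e^{-s'|t|^2}.$$
These have norm one, because $q\,\mathrm{Re}\,s=q'\,\mathrm{Re}\,s'=c$. The
first formula follows from
$$s|t-v|^2+s'|t-v'|^2
=c\sum_{l=1}^n\Big(t_l-\frac{sv_l+s'v'_l}{c}\Big)^2+z|v-v'|^2,$$
since a Gaussian integral is unchanged by a complex translation.

For the second, rotate $v-v'$ onto a coordinate axis. The other coordinates
contribute factors of norm one, so we may take $n=1$. A dilation reduces to
$|z|=1$. In that case put $\omega(t)=\sup_{v^2\leq t}\|\xi^z_v-\xi^z_0\|_q$, and
use the continuity of translation in $L^q(\R)$. \qed

\st{Lemma 6.2.} {\it Let $\beta>1$ satisfy $\pi/(2\beta)>\pi/2-\theta$, and put
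$\varphi(t)=\exp(1-(1+t)^\beta)$. There is a finite complex measure $\nu$ on
$\Omega$ such that
$$\varphi(t)=\int_\Omega e^{-zt}\,d\nu(z)\qquad(t\geq0).$$}

{\bf Proof.} Choose $\theta'$ with $\pi/2-\theta<\theta'<\pi/(2\beta)$. Let
$L_\pm$ be the rays $\arg\zeta=\pm\theta'$, oriented outwards. In the sector
between them, $|e^{-\zeta^\beta}|\leq\exp(-|\zeta|^\beta\cos\beta\theta')$.
Cauchy's formula gives
$$e^{-(1+t)^\beta}=\sum_\pm\frac{\pm1}{2\pi i}\int_{L_\pm}
\frac{e^{-\zeta^\beta}}{1+t-\zeta}\,d\zeta .$$
If $\zeta\in L_\pm$ and $\arg z=\pm\theta$, then $\mathrm{Re}(z\zeta)\leq0$,
because $\pi/2<\theta+\theta'<\pi$. Hence
$$\frac1{1+t-\zeta}=\int_{\arg z=\pm\theta}e^{-z(1+t-\zeta)}\,dz .$$
By Fubini's theorem we may take, on the ray $\arg z=\pm\theta$,
$$d\nu(z)=\frac{\pm e^{1-z}}{2\pi i}
\Big(\int_{L_\pm}e^{z\zeta-\zeta^\beta}\,d\zeta\Big)\,dz .$$
The inner integral is bounded in $z$, and $|e^{-z}|=e^{-|z|\cos\theta}$. So
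$\nu$ is finite. \qed

Note that $\varphi$ is decreasing, $\varphi(0)=1$ and
$\varphi(t)\leq e^{-t^\beta}$.

\section{From local norms to a Banach space}

\subsection*{\it \S 7.1. Extension of a norm given on sparse vectors}

For a set $Z$, let $c_{00}(Z)$ be the finitely supported complex functions on
$Z$, and let $\Sigma_t=\{b\in c_{00}(Z):\#\supp\,b\leq t\}$. Thus
$\Sigma_t=\{0\}$ for $t<1$. Write $\langle F,b\rangle=\sum_xF(x)b(x)$. The
functional $\Lambda$ in the next proof is a weighted sum of errors of sparse
approximation, of the kind used to define approximation spaces \cite{Pi}.

\st{Proposition 7.1.} {\it Let $\kappa_0\geq1$, $\lambda>1$, $M>0$, and let
$k=2^J$ with $J\geq1$ an integer. Let $N:\Sigma_k\to[0,\infty)$ satisfy
$N(cb)=|c|N(b)$ and
$$N(b+b')^2+N(b-b')^2\leq2\kappa_0\big(N(b)^2+N(b')^2\big)
\qquad(b,b'\in\Sigma_{k/2}).$$
Then there are a $\lambda\kappa_0$-Hilbertian Banach space $E$ and a linear map
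$\iota:c_{00}(Z)\to E$ such that
\begin{itemize}
\item[(1)] $\|\iota(a)\|^2\leq N(a)^2+\lambda^{-J}M^2\|a\|_2^2$ for
$a\in\Sigma_2$;
\item[(2)] if $\|F\|_2\leq M$ and $|\langle F,b\rangle|\leq N(b)$ for all
$b\in\Sigma_k$, then $|\langle F,a\rangle|\leq\sqrt2\,\|\iota(a)\|$ for all
$a\in c_{00}(Z)$.
\end{itemize}}

{\bf Proof.} For $a\in c_{00}(Z)$ and integers $j\leq J$, including negative
ones, put
$$\Lambda_j(a)^2=\inf_{b\in\Sigma_{2^j}}\big(N(b)^2+M^2\|a-b\|_2^2\big).$$
Taking $b=0$ shows that $\Lambda_j(a)\leq M\|a\|_2$. Define
$$\Lambda(a)^2=\sum_{j\leq J}w_j\Lambda_j(a)^2,\qquad
w_j=(\lambda-1)\lambda^{j-J-1}.$$
The weights add up to $1$, and those with $j\leq0$ add up to $\lambda^{-J}$.
Clearly $\Lambda(ca)=|c|\Lambda(a)$.

If $b,b'\in\Sigma_{2^{j-1}}$, then $b\pm b'\in\Sigma_{2^j}$. The hypothesis on
$N$ and the parallelogram law in $\ell^2(Z)$ therefore give
$$\Lambda_j(a+a')^2+\Lambda_j(a-a')^2
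\leq2\kappa_0\big(\Lambda_{j-1}(a)^2+\Lambda_{j-1}(a')^2\big).$$
Multiply by $w_j=\lambda w_{j-1}$ and sum. This shows that $\Lambda$ satisfies
(\ref{par}) with $\kappa=\lambda\kappa_0$.

The function $\Lambda$ need not be convex, so we pass to its second dual. Let
$E_*$ be the space of linear functionals $F$ on $c_{00}(Z)$ with
$|F|\leq c\Lambda$ for some $c$, normed by the least such $c$. For $F,F'\in E_*$
and $\Lambda(a)^2+\Lambda(a')^2\leq1$ we have
\begin{align*}
|(F+F')(a)+(F-F')(a')|&=|F(a+a')+F'(a-a')|\\
&\leq\sqrt{2\kappa}\,\big(\|F\|^2+\|F'\|^2\big)^{1/2}.
\end{align*}
By homogeneity, the supremum of the left side over such $a,a'$ is
$(\|F+F'\|^2+\|F-F'\|^2)^{1/2}$. Hence $E_*$ satisfies (\ref{par}). By the same
argument, so does its dual $E$. Let $\iota(a)\in E$ be evaluation at $a$. Then
$\|\iota(a)\|\leq\Lambda(a)$.

For (1), use $b=a$ in $\Lambda_j(a)$ when $j\geq1$, and $b=0$ when $j\leq0$. For
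(2), note that $|\langle F,a\rangle|\leq N(b)+M\|a-b\|_2$ for every
$b\in\Sigma_k$. So $|\langle F,a\rangle|\leq\sqrt2\,\Lambda_j(a)$ for every $j$,
and $F$ has norm at most $\sqrt2$ in $E_*$. \qed

\subsection*{\it \S 7.2. Proof of Theorem 5.3}

By Clarkson's inequality, $L^q$ is $\kappa_0$-Hilbertian with
$\kappa_0=2^{1-2/q}<2$ \cite{Cl}. Choose $q>2$ and $\beta$ with
$$\beta>\max\{1,\alpha/2\},\qquad \pi/(2\beta)>\pi/2-\theta .$$
For general $\alpha$, choose $\beta$ first and then take $q$ large. If
$\alpha\leq2$, any $q>2$ will do, with $\beta$ close to $1$; so in this case
$\kappa_0$ can be made as close to $1$ as we wish. It therefore suffices to
prove $(E_{\lambda\kappa_0})$ for every $\lambda>1$.

Let $\varphi$ and $\nu$ be as in Lemma 6.2, and write $\|\nu\|=|\nu|(\Omega)$.
Fix $\varepsilon\in(0,1)$ and $S>0$.

\medskip
{\it Step 1. The parameters.} These are chosen in the order $R,M,k,D$. What
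matters is that $M$ does not depend on $k$. By dominated convergence, choose
$R>0$ with
\begin{equation}\label{R}
\|\nu\|\int_\Omega\omega\Big(|z|\,\frac{1+\rho_2(S)^2}{R}\Big)^2\,d|\nu|(z)
\leq\varepsilon^2 .
\end{equation}
By (\ref{growth}), for each $y$ at most $\exp(A(j+2)^\alpha)$ points $x$ satisfy
$\rho_1(d(x,y))<j+1$. Since $2\beta>\alpha$,
$$M:=\sup_y\sum_x\varphi\Big(\frac{\rho_1(d(x,y))^2}{2R}\Big)
\leq\sum_{j\geq0}\exp\Big(A(j+2)^\alpha-\Big(\frac{j^2}{2R}\Big)^{\beta}\Big)
<\infty .$$
Choose $J\geq1$ with $\lambda^{-J}M^2\leq\varepsilon^2$, and put $k=2^J$. Choose
$D$ such that $L=\rho_1(D)^2$ satisfies $\varphi(L/2R)\leq\varepsilon/k$.
Finally apply Lemma 2.3 with this $L$ and with $n=k+1$. We obtain a finite set
$K$, which we may take non-empty, and a kernel $\Psi$ on $Z=Y\setminus K$.

\medskip
{\it Step 2. The local norm.} For $b\in\Sigma_k$, choose a set $C\subset Z$
containing $\supp\,b$ with $\#C\leq n$. Put $v_x=f_C(x)/\sqrt R\in\R^n$ and
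$$N(b)^2=2\|\nu\|\int_\Omega\Big\|\sum_xb(x)\,\xi^z_{v_x}\Big\|_q^2\,d|\nu|(z)
+2\varepsilon^2\|b\|_2^2 .$$
This does not depend on $C$ or on $f_C$. Indeed, two configurations in $\R^n$
with the same mutual distances differ by a rigid motion, and $\xi^z$ is radial.

For $b,b'\in\Sigma_{k/2}$ we can use one set $C$ for all of $b,b',b\pm b'$. So
$N$ satisfies the hypothesis of Proposition 7.1. Let $E$ and $\iota$ be given by
that proposition. If $x,y\in Z$ and $d(x,y)\leq S$, then Lemma 6.1, Lemma 2.3(2)
and (\ref{R}) give $N(\delta_x-\delta_y)^2\leq6\varepsilon^2$. By
Proposition 7.1(1),
\begin{equation}\label{upper}
\|\iota(\delta_x-\delta_y)\|\leq3\varepsilon\quad\mbox{if } d(x,y)\leq S,
\qquad \|\iota(\delta_x)\|\leq B:=\big(2\|\nu\|^2+3\big)^{1/2}.
\end{equation}

\medskip
{\it Step 3. Separating functionals.} For $x,y\in Z$ put
$$F_y(x)=\begin{cases}\varphi(\Psi(x,y)/R)&\mbox{if } d(x,y)\leq D,\\
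0&\mbox{otherwise.}\end{cases}$$
Then $F_y(y)=1$. If $d(x,y)\leq D$, then $\Psi(x,y)\geq\frac12\rho_1(d(x,y))^2$.
Hence $\|F_y\|_2\leq\|F_y\|_1\leq M$. If $d(x,y)>D$, then $\Psi(x,y)\geq L/2$, so
the discarded value $\varphi(\Psi(x,y)/R)$ is at most $\varepsilon/k$.

Let $b\in\Sigma_k$, and compute $N(b)$ with $C=\supp\,b\cup\{y\}$. By Lemmas 6.1
and 6.2,
$$\sum_xb(x)\,\varphi\Big(\frac{\Psi(x,y)}R\Big)
=\int_\Omega\int_{\R^n}\Big(\sum_xb(x)\,\xi^z_{v_x}\Big)\,\eta^z_{v_y}\ d\nu(z).$$
The H\"older and Cauchy--Schwarz inequalities now give
$$|\langle F_y,b\rangle|\leq
\Big(\|\nu\|\int_\Omega\Big\|\sum_xb(x)\,\xi^z_{v_x}\Big\|_q^2\,d|\nu|(z)\Big)^{1/2}
+\varepsilon\|b\|_2\leq N(b).$$
By Proposition 7.1(2),
\begin{equation}\label{lower}
|\langle F_y,a\rangle|\leq\sqrt2\,\|\iota(a)\|\qquad(a\in c_{00}(Z)).
\end{equation}

\medskip
{\it Step 4. The map.} Put $\chi(x)=\min\{1,\ \varepsilon\,d(x,K)/(BS)\}$.
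Define $f:Y\to E$ by $f(x)=\chi(x)\iota(\delta_x)$ on $Z$ and $f=0$ on $K$. By
(\ref{upper}), $f$ is bounded, and $\|f(x)-f(y)\|\leq4\varepsilon$ whenever
$d(x,y)\leq S$.

Suppose that $d(x,y)$ exceeds both $D$ and the diameter of the bounded set
$\{\chi<1\}$. We may assume that $\chi(y)=1$. Then $f(y)-f(x)=\iota(a)$, where
$a=\delta_y-\chi(x)\delta_x$ and $\langle F_y,a\rangle=1$. By (\ref{lower}),
$\|f(x)-f(y)\|\geq1/\sqrt2$.

Since $\varepsilon$ was arbitrary, the maps $\sqrt2f$ show that $Y$ has property
$(E_{\lambda\kappa_0})$. This proves Theorem 5.3, and with it Theorems 1.1 and
1.2. \qed

\end{document}
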